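\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\Xst}{\mathfrak{X}}
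\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ICS}{\mathcal{IC}}
\newcommand{\DTS}{\mathcal{DT}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gl}{GL}
\DeclareMathOperator{\Sl}{SL}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\DT}{DT}

\title[DT invariants in arbitrary characteristic]{Donaldson--Thomas invariants and intersection cohomology in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Meinhardt proved over the complex numbers that the Donaldson--Thomas sheaf of an abelian category of homological dimension one with symmetric Euler form is the intersection complex of its moduli space. We prove this in every characteristic, as an isomorphism of $\ell$-adic complexes. It is a special case of a canonical decomposition for smooth symmetric quotient stacks by reductive groups over a normal base, possibly of mixed characteristic. No prime is excluded, and stabilizers need not be linearly reductive or reduced. Without any symmetry assumption, we also show that the intersection complexes of the fibers of a GIT quotient of a smooth scheme form a universally locally acyclic family. In particular, the intersection Betti numbers of $\PP(V)\git G$ do not depend on the characteristic.
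\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Donaldson--Thomas invariants in the presence of strictly semistable objects go back to Joyce and Song \cite{JS} and to Kontsevich and Soibelman \cite{KS}. They are defined through a plethystic logarithm and have no obvious geometric meaning. Building on work of Efimov \cite{Ef}, Meinhardt and Reineke \cite{MR} identified them, for quivers with generic stability, with the intersection cohomology of moduli spaces. Meinhardt \cite{Me} extended this to abelian categories of homological dimension one; for curves see also \cite{MoR}. Davison and Meinhardt \cite{DM} lifted the result for quivers to an isomorphism of complexes. After work of Hennecart \cite{He} and of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u{a}durariu \cite{BDIKP}, this led to the BPS decomposition theorem of Hennecart and Kinjo \cite{HK} for smooth almost symmetric stacks with a good moduli space.

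These are theorems over $\CC$. The proofs pass to linear local models by Luna's slice theorem, which requires linearly reductive stabilizers. In positive characteristic, already the automorphism group $\Gl(2)$ of a double simple object fails this condition. Local models do exist for quivers \cite{DZ}. One can also transfer results about a fixed stack to all sufficiently large primes by spreading out (cf.\ \cite{GWZ}), but this says nothing about a given prime. The present paper removes the restriction on the characteristic. For abelian categories the result reads as follows.

\begin{theorem}\label{thmA}
Let $\kk$ be an algebraically closed field of any characteristic, $\ell$ a prime invertible in $\kk$, and $\cA_\kk$ an abelian category satisfying conditions (1)--(8) of \cite{Me}. Let $p:\Mst\to\Msp$ be the map from its moduli stack to its moduli space, and $\Msp^s\subset \Msp$ the simple locus. Then
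\[ p_*\Ql[\dim\Mst]\;\cong\;\Sym\Bigl(\ICS_{\overline{\Msp^s}}\otimes \Ho^*(B\Gm)[-1]\Bigr). \]
Consequently $\DTS=\ICS_{\overline{\Msp^s}}$. Thus $\DT_d$ is the compactly supported intersection cohomology of $\Msp_d$ if $\Msp^s_d\neq\emptyset$, and zero otherwise.
\end{theorem}

Conditions (1)--(6) provide a GIT presentation and a deformation theory. Condition (7) expresses homological dimension one, and (8) is the symmetry of the Euler form. What we use of them is recalled in section \ref{categories}.

Theorem \ref{thmA} is a special case of a result for all reductive groups and over a base. Let $S$ be a normal integral scheme of finite type over a field or an excellent Dedekind ring, with $\ell$ invertible on $S$. Let a split connected reductive group $G$ act on a smooth $S$-scheme $X$ of finite type with a good quotient $X\to M$ in the sense of GIT. Write $p:X/G\to M$ for the map from the quotient stack. The first step is to show that intersection complexes exist in families. This needs no symmetry.

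\begin{theorem}\label{thmB}
There is a complex $\ICS_{M/S}$ on $M$ which is universally locally acyclic over $S$ and restricts to the intersection complex on every geometric fiber of $M\to S$.
\end{theorem}

We call $X$ \emph{symmetric} if every one-parameter subgroup fixing a geometric point has equally many positive and negative weights on the tangent space there. A \emph{face} $\alpha=(A,F)$ consists of a torus $A\subset G$ and a connected component $F$ of $X^A$. It has a moduli space $M_\alpha=F\git Z_G(A)$ of some relative dimension $d_\alpha$, a finite map $g_\alpha:M_\alpha\to M$ and a Weyl group $W_\alpha$. For symmetric $X$, the tangent weights define a graded free $\Ho^*(BA)$-module $J_\alpha$ of rank one. The face is \emph{stable} if $F$ has a stable point for $Z_G(A)/A$. Precise definitions are in section \ref{quotients}.

\begin{theorem}\label{thmC}
If $X$ is symmetric, there are canonical isomorphisms
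\[ \pH^n(p_*\Ql)\;\cong\;\bigoplus_{\alpha}\Bigl(g_{\alpha*}\ICS_{M_\alpha/S}\otimes J_\alpha^{\,n-d_\alpha}\Bigr)^{W_\alpha},\qquad n\in\ZZ. \]
Here $\alpha$ runs through the finitely many conjugacy classes of stable faces, and $\pH^n$ is perverse cohomology relative to $S$. Over an algebraically closed field, $p_*\Ql$ is the direct sum of its shifted perverse cohomology sheaves.
\end{theorem}

Over $\CC$ this is the decomposition of \cite{HK} for quotient stacks, under a somewhat weaker symmetry assumption. Over a finite field it includes the action of Frobenius. It applies, for example, to semistable principal bundles on a curve in every characteristic (Example \ref{bundles}). It also extends to stacks which are quotients only \'etale locally on $M$ (Remark \ref{local}). We do not treat stacks without such presentations, or coefficients with $\ell$ equal to the characteristic.

Here are two applications.

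\begin{corollary}[Independence of the characteristic]\label{corA}
If $M$ is proper over $S$, all geometric fibers of $M$ have the same intersection Betti numbers. In particular, these numbers do not depend on the characteristic for
\begin{enumerate}
\item $\PP(V)\git G$, where $G$ is split reductive over $\ZZ$ and $V$ is any representation on a lattice, for instance the forms of a given degree;
\item the moduli space of semistable vector bundles of given rank and degree on a smooth projective curve of given genus.
\end{enumerate}
\end{corollary}

This holds although stabilizers, and even the stalks of the intersection complex, can change at small primes (Example \ref{sl2}).

\begin{corollary}[Potentials]\label{corB}
Let $X$ be symmetric over an algebraically closed field of positive characteristic. Let $\cL$ be the pull-back of an Artin--Schreier sheaf along a function on $M$. Then
\[ \Ho^*(X/G,p^*\cL)\cong\bigoplus_\alpha\Bigl(\Ho^*\bigl(M_\alpha,\ICS_{M_\alpha}[-d_\alpha]\otimes g_\alpha^*\cL\bigr)\otimes J_\alpha\Bigr)^{W_\alpha}. \]
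\end{corollary}

The proof uses no slices and no vanishing cycles. Fixed loci of tori are smooth in every characteristic, so we stratify $M$ by the maximal tori of the stabilizers. The multiplicity of a stratum in $p_*\Ql$ is then a space of polynomials. We bound it from below by Hall induction and from above by restricting to subtori of corank one. For Theorem \ref{thmB} we describe the intersection complex as the part of a perverse cohomology sheaf of $p_*\Ql$ killed by an ideal of $\Ho^*(BG)$. This description commutes with specialization.

Several ingredients come from earlier work. Approximation of $p$ by proper maps is due to Davison and Meinhardt \cite{DM} for quivers and to Kinjo \cite{Ki} in general. Faces and Hall induction appear in \cite{He,BHIK,BDIKP}, and the shuffle formula goes back to \cite{KS}. Reading off multiplicities from the map $i^!\to i^*$ follows de Cataldo and Migliorini \cite{dCM}. The reduction to corank one is in the spirit of Chang and Skjelbred \cite{CS}.

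Section \ref{quotients} contains the invariant theory and section \ref{sheaves} the basic properties of $p_*\Ql$. In section \ref{main} we prove Theorem \ref{thmC} over an algebraically closed field and deduce Theorem \ref{thmA}. Section \ref{families} treats a general base. The computation of the multiplicities is postponed to section \ref{mult}.

\section{Quotient stacks and their moduli spaces}\label{quotients}

\subsection{Good quotients}

Let $S$, $G$ and $X$ be as in the introduction. We fix a split maximal torus and a Borel subgroup $T\subset B\subset G$, with Weyl group $W$, and write $\fg$ for the Lie algebra of $G$. A \emph{good quotient} is an affine invariant morphism $q:X\to M$ to a separated $S$-scheme of finite type with $\OO_M=(q_*\OO_X)^G$. We put $\Xst=X/G$.

The following facts are in \cite{Se,Al}. The map $q$ is surjective, and each geometric fiber contains exactly one closed orbit. The sheaf $(q_*\cF)^G$ is coherent for every coherent equivariant $\cF$. Good quotients commute with flat base change, and with arbitrary base change up to universal homeomorphism. Universal homeomorphisms do not affect \'etale sheaves, so we identify $M_s$ with $X_s\git G$ for a geometric point $s$ of $S$.

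Over an algebraically closed field, $G_y$ denotes the \emph{reduced} stabilizer of $y$. If $Gy$ is closed, then $G_y$ is reductive, though possibly disconnected \cite{Ri}. We use Kempf's theorem \cite{Ke} in the following form.
\begin{enumerate}
\item[(K)] For every $y$ there is a one-parameter subgroup $\lambda$ such that $\lim_{t\to0}\lambda(t)y$ exists and has closed orbit. One can choose $\lambda$ to centralize any given torus in $G_y$.
\end{enumerate}
The second sentence holds because Kempf's optimal parabolic contains $G_y$, and each of its maximal tori contains an optimal $\lambda$.

\subsection{Faces}

A \emph{face} is a pair $\alpha=(A,F)$ of a subtorus $A\subset T$ and a connected component $F$ of $X^A$. The scheme $F$ is smooth and is preserved by the connected reductive group $L=Z_G(A)$. The finite group $W_\alpha$ is the stabilizer of $F$ in $N_G(A)/L$. We consider faces up to conjugation by $W$. Over an algebraically closed field this is the same as conjugation by $G$.

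The scheme $X$ is covered by finitely many $T$-stable affine opens, each generated by finitely many weight vectors. Hence only finitely many tori occur as identity components of $T$-stabilizers of geometric points. For the same reason, $A$ has cocharacters $\lambda$ with $X^\lambda=X^A$ and $Z_G(\lambda)=L$. We call these \emph{generic}.

For generic $\lambda$, let $P_\lambda$ be the associated parabolic, and let $F_\lambda\subset X$ be the locus of points with $\lambda$-limit in $F$. As $q$ is affine, $F_\lambda$ is closed. It is smooth and $P_\lambda$-stable, and the limit map $F_\lambda\to F$ is a retraction, equivariant for $P_\lambda\to L$. We obtain a projective morphism
\[ f_\lambda:G\times_{P_\lambda}F_\lambda\longrightarrow X. \]

Over a field the next two lemmas are known \cite{Lu,BGM}. We include the short proofs.

\begin{lemma}\label{finite}
The good quotient $M_\alpha=F\git L$ exists, and $g_\alpha:M_\alpha\to M$ is finite.
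\end{lemma}
\begin{proof}
Take the relative spectrum of $(q_*\OO_F)^L$ over $M$. By the limit map, this algebra embeds into $(q_*\OO_{F_\lambda})^{P_\lambda}=(q_*f_{\lambda*}\OO)^G$, which is coherent.
\end{proof}

\begin{lemma}\label{closed}
Over an algebraically closed field, let $z\in X^A$. Then $Gz$ is closed if and only if $Lz$ is closed. Moreover, $G_z$ and $L_z$ have the same rank.
\end{lemma}
\begin{proof}
If $Gz$ is not closed, (K) gives a one-parameter subgroup of $L$ moving $z$ to a limit outside $Gz$. Conversely, the tangent space of $(G/G_z)^A$ at the base point is $(\fg/\operatorname{Lie}G_z)^A$, which is the image of $\operatorname{Lie}L$. The same holds at every fixed point. So all $L$-orbits in $(Gz)^A$ are open, hence closed, in $(Gz)^A$. Finally, a maximal torus of $G_z$ containing $A$ lies in $L$.
\end{proof}

\subsection{The rank stratification}

The \emph{rank} of a geometric point $x$ of $M$ is the rank of $G_z$ for $z$ in the closed orbit over $x$. By Lemma \ref{closed}, the locus of rank at least $r$ is a finite union of sets $g_\alpha(M_\alpha)$ with $\dim A\ge r$. It is therefore closed.

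Suppose that $S=\Spec\kk$ with $\kk$ algebraically closed. Let $M^s_\alpha\subset M_\alpha$ be the open set of points whose image has rank exactly $\dim A$. Let $F^s\subset F$ be its preimage, and put $\Sigma_\alpha=g_\alpha(M_\alpha^s)$. We call $\alpha$ \emph{stable} if $M^s_\alpha\ne\emptyset$. Over a general base, we call $\alpha$ stable if the components of the geometric generic fiber of $F$, which are Galois conjugate, are stable.

\begin{proposition}\label{strata}
Over $\kk$ the following holds.
\begin{enumerate}
\item The locus of rank $r$ is the disjoint union of the $\Sigma_\alpha$, where $\alpha$ runs through the finitely many classes of stable faces with $\dim A=r$. Each $\Sigma_\alpha$ is irreducible, and is open and closed in this locus.
\item The group $L/A$ acts on $F^s$ with finite stabilizers and closed orbits.
\item The fibers of the finite map $M^s_\alpha\to\Sigma_\alpha$ are the $W_\alpha$-orbits. The image of $z\in F^s$ has stabilizer $W_z=N_{G_z}(A)/Z_{G_z}(A)$.
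\end{enumerate}
\end{proposition}
\begin{proof}
If $z\in F^s$ has closed orbit, then $L_z$ is reductive with central maximal torus $A$, so $L_z^\circ=A$. Thus the closed orbits in $F^s$ have the largest possible dimension, and all orbits are closed. This proves (2).

Every closed $G$-orbit contains a point $z$ such that $A=T_z^\circ$ is a maximal torus of $G_z$. So it lies over some $\Sigma_\alpha$, and only finitely many faces are stable. Now let $z\in F^s$ and $gz\in F'^s$ for stable faces $(A,F)$ and $(A',F')$. Then $gAg^{-1}$ and $A'$ are maximal tori of $G_{gz}$. Changing $g$ by an element of $G_{gz}$, we get $gAg^{-1}=A'$, and hence $gF=F'$. This proves disjointness and (3). Finally, $\Sigma_\alpha$ is the intersection of the irreducible closed set $g_\alpha(M_\alpha)$ with the open locus of rank at most $r$.
\end{proof}

\subsection{Symmetry}

\begin{definition}
We call $X$ \emph{symmetric} if $\dim(T_yX)^{\lambda>0}=\dim(T_yX)^{\lambda<0}$ for all geometric points $y$ and all $\lambda:\Gm\to G_y$. Tangent spaces are taken relative to $S$.
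\end{definition}

As $\fg$ has equally many positive and negative weights, this is a condition on the tangent complex of $\Xst$. The weights are constant on components of $X^\lambda$, so by Lemma \ref{closed} it suffices to test points with closed orbit. In particular, the almost symmetric quotient stacks of \cite{HK} are symmetric in our sense.

Let $X$ be symmetric and $\alpha=(A,F)$ a face. Put
\[ H_A=\Ho^*(BA)=\Sym\bigl(X^*(A)\otimes\Ql(-1)\bigr), \]
with characters in degree two. The virtual $A$-module $T_zX-\fg$ does not depend on $z\in F$. For a primitive character $\chi$ of $A$, let $m(\chi)\in\ZZ$ be the total multiplicity in it of the positive multiples of $\chi$. Symmetry says that $\sum_\chi m(\chi)\operatorname{sign}\langle\chi,\lambda\rangle=0$ for all cocharacters $\lambda$ of $A$. Comparing two adjacent chambers on either side of the wall $\chi^\perp$ gives $m(\chi)=m(-\chi)$. We define
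\[ e_\alpha=\prod_{\{\pm\chi\}}\chi^{m(\chi)},\qquad J_\alpha=e_\alpha H_A. \]
The rational function $e_\alpha$ is well defined up to sign. So $J_\alpha$ is a canonical graded $W_\alpha$-stable fractional ideal of $H_A$. We write $J_\alpha^j$ for its part of degree $j$, which carries the Tate twist $(-j/2)$.

For generic $\lambda$, the quotient of Euler classes
\[ e_\lambda=e\bigl((T_zX)^{\lambda<0}\bigr)\big/e\bigl(\fg^{\lambda<0}\bigr) \]
is a nonzero rational multiple of $e_\alpha$.

\begin{example}\label{bundles}
For a semisimple group, the components of the stack of semistable principal bundles on a smooth projective curve are smooth quotient stacks with good quotients, in any characteristic \cite{GLSS}. A one-parameter subgroup $\lambda$ of $\Aut(E)$ reduces $E$ to two opposite parabolics. By semistability, the bundles $\operatorname{ad}(E)^{\lambda>0}$ and $\operatorname{ad}(E)^{\lambda<0}$, whose degrees are opposite, both have degree zero. They have the same rank, so the stack is symmetric by Riemann--Roch.
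\end{example}

\section{Some background on $\ell$-adic sheaves}\label{sheaves}

\subsection{Relative perverse sheaves}

From now on all sheaves have coefficients in $\Ql$ and all functors are derived. We abbreviate ``universally locally acyclic over $S$'' to ULA.

\begin{theorem}[{\cite[Theorems 1.1, 1.9, 1.10]{HS}}]\label{HS}
Let $Y$ be separated of finite type over $S$. There is a t-structure on $D^b_c(Y)$ defined by the perverse conditions on all geometric fibers. Its truncation functors preserve ULA complexes. Restriction to the generic fiber is fully faithful on the ULA objects of its heart.
\end{theorem}

The last statement uses that $S$ is normal. We denote the cohomology functors by $\pH^n$. Restriction to geometric fibers is t-exact, and the kernel of a morphism between ULA objects of the heart is ULA.

We also use a standard fact about finite stabilizers. Let a reductive group $G$ act on a smooth $S$-scheme $Z$ with finite stabilizers and good quotient $Y$. Then $c:Z/G\to Y$ is proper with finite diagonal. As finite group schemes have no higher rational cohomology, $c_!\Ql=c_*\Ql=\Ql$, and this persists after any base change (cf.\ \cite[\S5]{Ol}). Hence $\Ql$ is ULA on $Y$, and the geometric fibers of $Y$ are rationally smooth. By Proposition \ref{strata}(2), this applies to $M^s_\alpha$.

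\subsection{Approximation by projective morphisms}

We write $K=p_*\Ql$. No symmetry is assumed until section \ref{fieldcase}.

\begin{proposition}\label{approx}
\begin{enumerate}
\item The formation of $K$ commutes with base change on $M$, in particular with restriction to points of $M$ and to geometric fibers over $S$.
\item Each $\pH^n(K)$ is constructible and ULA.
\item Over an algebraically closed field, $K$ is a direct sum of shifted simple perverse sheaves, with finitely many in each degree.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V_0$ be the sum of a faithful representation of $G$ and its dual. Put $V=V_0^{\oplus N}$ and $\Pi=G/B\times\PP(V)$. Every nontrivial cocharacter has a negative weight on $V_0$. The complement of the stable locus $\PP(V)^s$ is a finite union of sets $G\cdot\PP(V^{\lambda\ge0})$. It therefore has codimension at least $b=N-\dim G$ in every fiber.

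Let $A_1,\dots,A_t$ be the nontrivial tori occurring as identity components of $T$-stabilizers on $X\times\Pi$. Choose a character $\theta$ of $T$ whose line bundle $\OO(\theta)$ on $G/B$ is ample, and such that no $w\theta$ with $w\in W$ is trivial on any $A_i$. Let $Z\subset X\times\Pi$ be the semistable locus, relative to $M$, for $\OO(\theta)\boxtimes\OO(a)$. Its good quotient $\pi:Y\to M$ is projective. For $a\gg0$ we have two properties.
\begin{itemize}
\item $Z$ contains $X\times G/B\times\PP(V)^s$, by the Hilbert--Mumford criterion.
\item No character $w\theta+a\nu$, with $\nu$ a weight of $V$, is trivial on any $A_i$.
\end{itemize}

Consider a closed orbit in a geometric fiber of $Z\to Y$. Its stabilizer is reductive and, by semistability, a maximal torus of it acts trivially on the fiber of the line bundle. If this torus were nontrivial, it would be conjugate to some $A_i$. But at a fixed point, $A_i$ acts on the fiber by one of the characters $\pm(w\theta+a\nu)$. So closed orbits have finite stabilizers, and then so do all orbits in $Z$.

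Let $M'\to M$ be a base change, indicated by primes, and let $K'$ be the direct image of $\Ql$ from $X'/G$. The complement of $Z'$ in $X'\times\Pi$ has codimension at least $b$ in each fiber over $X'$. By relative semi-purity \cite[Cycle, 2.2.8]{De}, the direct images of $\Ql$ from $(X'\times\Pi)/G$ and from $Z'/G$ to $M'$ agree in degrees at most $2b-2$. The second is $\pi'_*\Ql$. The first is $K'\otimes\Ho^*(\Pi)$ by Leray--Hirsch, since $\Ho^*(\Pi)$ is generated by Chern classes of equivariant line bundles. Thus
\[ \tau_{\le2b-2}K'\quad\text{is a direct summand of}\quad\tau_{\le 2b-2}\,\pi'_*\Ql, \]
compatibly with base change. The same then holds for the perverse truncations.

As $b$ is arbitrarily large, (1) follows from proper base change. Part (2) follows from Theorem \ref{HS}, because $\pi_*\Ql$ is ULA. Part (3) follows from the Decomposition Theorem \cite{BBD}, because $Y$ is rationally smooth.
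\end{proof}

\subsection{Stalks}

Over $\CC$ the next statement is a consequence of the slice theorem.

\begin{proposition}\label{stalk}
Over an algebraically closed field, let $z$ be a point of the closed orbit over $x\in M$, and let $A$ be a maximal torus of $G_z$. Then restriction gives isomorphisms
\[ \cH^*(K)_x\cong\Ho^*(BG_z)\cong H_A^{W_z}. \]
\end{proposition}
\begin{proof}
The second isomorphism is the usual description of the cohomology of the classifying stack of a reductive group. Put $\Phi=q^{-1}(x)$ and $O=Gz$. By Proposition \ref{approx}(1) the stalk is $\Ho^*_G(\Phi)$. Moreover $\Ho^*_G(O)=\Ho^*(BG_z)$, since $G/G_z\to O$ is a universal homeomorphism. So it suffices to prove:
\[ \Ho^n_G(\Phi,\cF)=0\ \text{ for every equivariant constructible sheaf $\cF$ with }\cF|_O=0. \]

For a cocharacter $\lambda$ of $T$, let $\Phi_\lambda\subset\Phi$ be the closed $P_\lambda$-stable set of points with $\lambda$-limit in $O$. There are only finitely many different pairs $(\Phi_\lambda,P_\lambda)$. By (K) they give a proper surjection
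\[ h:\bigsqcup G\times_{P_\lambda}\Phi_\lambda\longrightarrow\Phi. \]
The action of $\lambda$ contracts $\Phi_\lambda$ onto $O^\lambda$ and commutes with $Z_G(\lambda)$. By the contraction lemma for $\Gm$-equivariant sheaves (see \cite{Br}),
\[ \Ho^*_{P_\lambda}(\Phi_\lambda,\cF)=\Ho^*_{Z_G(\lambda)}(\Phi_\lambda,\cF)=\Ho^*_{Z_G(\lambda)}(O^\lambda,\cF)=0. \]
Hence $\Ho^n_G(\Phi,\cF)\cong\Ho^{n-1}_G(\Phi,\mathcal{C})$, where $\mathcal C$ is the cone of $\cF\to h_*h^*\cF$. As $h$ is surjective, $\mathcal C$ lies in degrees $\ge0$. Its cohomology sheaves vanish on $O$ by proper base change. The claim is trivial for $n<0$, so it follows for all $\cF$ by induction on $n$.
\end{proof}

\section{DT sheaves and intersection complexes}\label{main}

In this section $S=\Spec\kk$ with $\kk$ algebraically closed.

\subsection{Supports and multiplicities}

Let $\alpha=(A,F)$ be a stable face and $i:\Sigma_\alpha\to M$ the inclusion. We have $\dim\Sigma_\alpha=\dim M_\alpha=d_\alpha$.

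\begin{lemma}\label{onstratum}
Restriction along $F^s/L\to\Xst$ induces an isomorphism
\[ \cH^*(i^*K)\cong(g_{\alpha*}\Ql\otimes H_A)^{W_\alpha} \]
of sheaves on $\Sigma_\alpha$.
\end{lemma}
\begin{proof}
Let $K_\alpha$ be the direct image of $\Ql$ along $F^s/L\to M^s_\alpha$. By Propositions \ref{strata}(2) and \ref{stalk}, its stalks are $H_A$. First Chern classes give a map from the constant sheaf $\Sym(X^*(L)\otimes\Ql(-1))$ to $\cH^*(K_\alpha)$. On each stalk this is the restriction to $H_A$, which is onto because $A$ is central in $L$. So $\cH^*(K_\alpha)$ is canonically the constant sheaf $H_A$. This defines the map in the lemma. By Proposition \ref{strata}(3), its stalks are the isomorphisms of Proposition \ref{stalk}.
\end{proof}

Let $\cJ_\alpha^*\subset\cH^*(i^*K)$ be the image of $\cH^*(i^!K)$. Its stalk at $x$ is a subspace of $H_A^{W_z}$. It consists of the classes on $\Xst$ over the strict henselization at $x$ which vanish on the complement of $p^{-1}(\Sigma_\alpha)$.

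The ring $R=\Ho^*(BG)$ acts on $K$, and hence on $\bigoplus_n\pH^n(K)$.

\begin{proposition}\label{supports}
There is a canonical $R$-stable decomposition
\[ \pH^n(K)=\bigoplus_\alpha\cP^n_\alpha \]
over the classes of stable faces, where $\cP^n_\alpha$ is the intermediate extension of $\cJ_\alpha^{n-d_\alpha}[d_\alpha]$ from a dense open subset of $\Sigma_\alpha$. A homogeneous $\rho\in R$ acts on $\cP^*_\alpha$ by zero if its image in $H_A$ is zero, and injectively otherwise.
\end{proposition}
\begin{proof}
Decompose $K$ as in Proposition \ref{approx}(3). Let $P$ be a simple perverse sheaf occurring in it, and let $\Sigma_\alpha$ contain the generic point of its support. On the open locus of rank at most $\dim A$, the sheaf $P$ is supported on $\Sigma_\alpha$. So it is, up to shift, a summand of $i^*K$. By Lemma \ref{onstratum}, the cohomology sheaves of $i^*K$ are summands of sums of copies of $g_{\alpha*}\Ql$. Since $M^s_\alpha$ is rationally smooth and $g_\alpha$ is finite, $g_{\alpha*}\Ql[d_\alpha]$ is a sum of simple perverse sheaves with full support $\Sigma_\alpha$. Therefore $P$ has support $\overline{\Sigma}_\alpha$.

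Let $\cP^n_\alpha\subset\pH^n(K)$ be the sum of the simple subobjects with support $\overline\Sigma_\alpha$. Let $P$ be a simple perverse sheaf with any other support. On a dense open subset of $\Sigma_\alpha$, the complex $i^!P$ lies in degrees $>-d_\alpha$ and $i^*P$ in degrees $<-d_\alpha$. So $i^!P\to i^*P$ is zero on cohomology sheaves there. For support $\overline\Sigma_\alpha$ this map is an isomorphism. This identifies $\cP^n_\alpha$ generically with $\cJ^{n-d_\alpha}_\alpha[d_\alpha]$.

A morphism of semisimple complexes acts on both sides through its component between the summands with support $\overline\Sigma_\alpha$. Hence the identification is independent of the decomposition and is $R$-linear. The last statement follows because $H_A$ is a domain.
\end{proof}

If $\Sigma_\alpha$ is open, then $\cJ^0_\alpha=\Ql$. In this case $\cP_\alpha^{d_\alpha}$ is the intersection complex of the component $\overline\Sigma_\alpha$ of $M$.

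\subsection{The main result over a field}\label{fieldcase}

The following theorem is proven in section \ref{mult}.

\begin{theorem}\label{multiplicity}
Let $X$ be symmetric, $\alpha$ a stable face, and $z\in F^s$ a point over $x\in\Sigma_\alpha$. Then $\cJ^*_{\alpha,x}=J_\alpha^{W_z}$ inside the fraction field of $H_A$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmC} over $\kk$]
By Lemma \ref{onstratum}, both $\cJ^j_\alpha$ and $(g_{\alpha*}\Ql\otimes J^j_\alpha)^{W_\alpha}$ are subsheaves of $g_{\alpha*}\Ql\otimes(H_A^j+J_\alpha^j)$ on $\Sigma_\alpha$. By Theorem \ref{multiplicity} they have the same stalks, so they are equal. Intermediate extension commutes with finite direct images and with $W_\alpha$-invariants. Therefore
\[ \cP^n_\alpha\cong\bigl(g_{\alpha*}\ICS_{M_\alpha}\otimes J_\alpha^{n-d_\alpha}\bigr)^{W_\alpha}. \]
Here the action of $W_\alpha$ on $g_{\alpha*}\ICS_{M_\alpha}$ extends the natural one on $g_{\alpha*}\Ql$. No choices enter this isomorphism. Now apply Propositions \ref{supports} and \ref{approx}(3).
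\end{proof}

\begin{remark}\label{local}
The isomorphism commutes with \'etale base change on $M$ and depends only on the stack. Indeed, after choosing $A\cong\Gm^r$, the stack $F/L$ is a component of the stack of maps $B\Gm^r\to\Xst$, and $W_\alpha$ is its stabilizer in $\Gl(r,\ZZ)$, as in \cite{BHIK}. The ideal $J_\alpha$ is determined by the tangent complex. Since morphisms of perverse sheaves glue, the formula for $\pH^n(p_*\Ql)$ holds for every stack of finite type which has our form \'etale locally on $M$. In characteristic zero, such presentations exist for all smooth stacks with affine diagonal and a good moduli space \cite{AHR}. A disconnected reductive group $G\subset\Gl(n)$ is handled by passing to $\Gl(n)\times_GX$.
\end{remark}

\subsection{Abelian categories}\label{categories}

Let $\cA_\kk$ satisfy conditions (1)--(8) of \cite{Me}. We use the following consequences of them \cite[\S3]{Me}, none of which involves the slice theorem.
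\begin{enumerate}
\item[(a)] $\Mst=\bigsqcup_dX_d/G_d$, where $G_d$ is a product of general linear groups and $X_d$ is smooth with good quotient $\Msp_d$. The points of $X_d$ are objects with a basis of their underlying graded vector space. The closed orbits are the semisimple objects.
\item[(b)] The stabilizer of $E$ is $\Aut(E)$, and the tangent complex at $E$ has class $\Ext^1(E,E)-\End(E)$.
\item[(c)] The direct sum map $\prod_{i=1}^r X_{d_i}\to X_{d_1+\dots+d_r}$ is finite and injective. Its image is the fixed locus of the torus $\Gm^r$ scaling the summands.
\item[(d)] The form $(E,E')=\dim\Hom(E,E')-\dim\Ext^1(E,E')$ is locally constant and symmetric.
\end{enumerate}

By (c) and Lemma \ref{finite}, the map $\oplus:\Msp\times\Msp\to\Msp$ is finite. The functor $\Sym$ is formed with respect to the product $\oplus_*(-\boxtimes-)$. As in \cite{Me}, the Donaldson--Thomas sheaf is defined by $\DTS|_{\Msp_0}=0$ and
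\begin{equation}\label{DT}
p_!\Ql[\dim\Mst]=\Sym\Bigl(\frac{\DTS}{\LL^{1/2}-\LL^{-1/2}}\Bigr),
\end{equation}
and $\DT_d=\Ho^*_c(\Msp_d,\DTS)$. We read this equation in the split Grothendieck ring of semisimple complexes, completed with respect to $d$ and $\LL^{-1/2}$, where $\LL^{1/2}$ is the shift $[-1]$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $E=E_1\oplus\dots\oplus E_r$ with simple, not necessarily distinct, summands. The torus $A=\Gm^r$ scaling them is maximal in $\Aut(E)$. Write $H_A=\Ql[u_1,\dots,u_r]$. By (b), for $i\neq j$ the weight $u_j-u_i$ has multiplicity $-(E_i,E_j)$ in the tangent complex. So $X_d$ is symmetric by (d).

By (a) and (c), the classes of stable faces correspond to unordered tuples $(c_1,\dots,c_r)$ of connected components of $\Mst$ which contain a simple object. For such a face, $M_\alpha=\prod_i\Msp_{c_i}$ up to universal homeomorphism, and $g_\alpha=\oplus$. The group $W_\alpha$ is the stabilizer of the tuple in the symmetric group. Moreover
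\[ e_\alpha=\prod_{i<j}(u_j-u_i)^{-(c_i,c_j)},\qquad d_\alpha=r-\sum_i(c_i,c_i),\qquad\dim\Mst=-\sum_{i,j}(c_i,c_j). \]
In cohomological degrees this gives $\dim\Mst-d_\alpha-\deg e_\alpha=-r$. By Theorem \ref{thmC}, the face therefore contributes to $p_*\Ql[\dim\Mst]$ the $W_\alpha$-invariants of
\[ \oplus_*\Bigl(\boxtimes_{i=1}^r\ \ICS_{\Msp_{c_i}}\otimes\Ql[u_i][-1]\Bigr). \]
Here $W_\alpha$ acts generically by permutations, twisted by its character on $e_\alpha$.

A transposition of two entries equal to $c$ multiplies $e_\alpha$ by $(-1)^{(c,c)}$. This is the Koszul sign for $\ICS_{\Msp_c}[-1]$, which is generically $\Ql$ in degree $(c,c)$. Summing over all faces thus gives the symmetric algebra in the theorem.

The dual of $\Ho^*(B\Gm)[-1]$ has class $\LL^{-1/2}+\LL^{-3/2}+\dots=(\LL^{1/2}-\LL^{-1/2})^{-1}$. So Verdier duality shows that $\ICS_{\overline{\Msp^s}}$ solves \eqref{DT}. The solution is unique by induction on $d$.
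\end{proof}

\section{Families and mixed characteristic}\label{families}

We return to a general base $S$, with geometric generic point $\bar\eta$.

\subsection{The relative intersection complex}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $X$ is connected, so that $X$ and $M$ are integral. As $q$ is surjective and $X\to S$ is smooth, $M\to S$ is universally open. Its fibers are therefore of one pure dimension $d$. The components of $M_{\bar\eta}$ are Galois conjugate, so their open strata have the same rank $r$. The locus of rank at least $r$ is closed and contains the generic fiber. Hence it is all of $M$.

The ring $R$ is generated by Chern classes of representations. So it acts on $K$ over $S$, up to Tate twists which we omit. For a subtorus $A\subset T$, let $I_A$ be the kernel of $R\to H_A$. This map is finite, so $R/I_A$ has Krull dimension $\dim A$. Let $I$ be the intersection of the $I_A$ for the open strata of $M_{\bar\eta}$. Then $\dim R/I=r$. Choose homogeneous generators $\rho_j$ of $I$, and define
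\[ \ICS_{M/S}=\ker\Bigl((\rho_j)_j:\pH^d(K)\longrightarrow\bigoplus_j\pH^{d+\deg\rho_j}(K)\Bigr). \]
This is ULA by Proposition \ref{approx}(2) and Theorem \ref{HS}. By Proposition \ref{approx}(1), its restriction to a geometric fiber $M_s$ is the part of $\pH^d(K_s)$ killed by $I$. We must show that this part is $\ICS_{M_s}$.

By Proposition \ref{supports}, $\pH^d(K_s)$ is the sum of $\ICS_{M_s}$ and of the $\cP^d_\alpha$ for the strata of $M_s$ which are not open. Strata of rank $r$ are open by Proposition \ref{strata}(1), so the latter have $\dim A>r$. For them $I\not\subset I_A$, and some $\rho_j$ acts injectively on $\cP^d_\alpha$. Thus the part killed by $I$ is contained in $\ICS_{M_s}$. For $s=\bar\eta$ equality holds, by the definition of $I$.

It remains to see that $I$ kills $\ICS_{M_s}$ for all $s$. The sheaf $\Ql$ on $M$ lies in relative perverse degrees at most $d$. So the unit $\Ql\to K$ induces a morphism
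\[ \sigma:\Ql[d]\longrightarrow\pH^d(K). \]
A perverse sheaf with support of dimension less than $d$ receives no nonzero map from $\Ql[d]$. Hence, on each geometric fiber, $\sigma$ is the canonical map $\Ql[d]\to\ICS_{M_s}$.

Put $P=\pH^{d+\deg\rho_j}(K)$. It lies in ordinary degrees at least $-d$, so $\rho_j\sigma$ is a global section of $\cH^{-d}(P)$. This section vanishes on $M_{\bar\eta}$. Since $P$ is ULA, the stalk of $\cH^{-d}(P)$ at any geometric point is its space of sections on the Milnor fiber over $\bar\eta$. Therefore $\rho_j\sigma=0$ everywhere. So $\rho_j$ vanishes on $\ICS_{M_s}$ over the smooth locus of $M_s$, and hence on $\ICS_{M_s}$.
\end{proof}

By Theorem \ref{HS}, $\ICS_{M/S}$ is the unique ULA relatively perverse extension of the intersection complex of the generic fiber. In particular, it is equivariant for automorphisms of $M$ over $S$.

\subsection{The main result over a base}

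\begin{proof}[Proof of Theorem \ref{thmC}]
Both sides are relatively perverse and ULA, by Proposition \ref{approx}(2), Theorem \ref{thmB} and Lemma \ref{finite}. The stable faces over $\bar\eta$ are the components of the geometric generic fibers of the stable faces over $S$. Grouping these components into $W_\alpha$-orbits, we see that both sides restrict over $\bar\eta$ to the two sides of the isomorphism of section \ref{fieldcase}. That isomorphism involves no choices, so it commutes with the Galois group and descends to the generic fiber. By Theorem \ref{HS} it extends uniquely over $S$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{corA} and \ref{corB}]
If $M$ is proper, the direct image of the ULA complex $\ICS_{M/S}$ on $S$ is lisse. Its stalks are the intersection cohomology groups of the fibers.

For (1), take $X=\PP(V)^{ss}$ over $\ZZ[1/\ell]$. In characteristic zero the Betti numbers do not depend on $\ell$, so varying $\ell$ covers all primes. For (2), lift the curve to the Witt vectors. The relative moduli space is a projective good quotient of an open subscheme of a Quot scheme \cite{La}, and this subscheme is smooth because there are no obstructions on a curve. In characteristic zero the Betti numbers depend only on genus, rank and degree \cite{MoR}.

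Corollary \ref{corB} follows from Theorem \ref{thmC} and the projection formula for the lisse sheaf $\cL$.
\end{proof}

\begin{example}\label{sl2}
Let $G=\Sl(2)$ act on $X=\fg^{\oplus m}$ over $\ZZ[1/\ell]$, with $m\ge2$ and $\ell$ odd. The stable faces are $(1,X)$ and $\alpha=(T,\mathfrak t^{\oplus m})$. We have $J_\alpha=u^{m-1}\Ql[u]$, and $W$ acts by $u\mapsto-u$. Let $z\in\mathfrak t^{\oplus m}$ be a nonzero geometric point.

In characteristic different from two, $G_z=T$. By Theorem \ref{thmC} and Proposition \ref{stalk}, the stalk of the intersection complex at $q(z)$ is $\Ql[u]/(u^{m-1})$ up to shift, of dimension $m-1$. In characteristic two, $\mathfrak t$ consists of scalar matrices and $G_z=\Sl(2)$. Only the even powers of $u$ remain, and the stalk has dimension $\lfloor m/2\rfloor$. So the singularities change at the prime two, while $\ICS_{M/S}$ is still ULA there.
\end{example}

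\section{Proof of Theorem \ref{multiplicity}}\label{mult}

We work over an algebraically closed field. Let $X$ be symmetric, $\alpha=(A,F)$ a stable face with $r=\dim A$, and $z\in F^s$ a point over $x$.

\subsection{The lower bound}

We show $J_\alpha^{W_z}\subset\cJ^*_{\alpha,x}$. Neither side changes if we replace $M$ by an \'etale neighbourhood of $x$, $X$ by its pull-back, and $F$ by the component containing $z$. Since $g_\alpha$ is finite, a suitable neighbourhood separates the points of $g_\alpha^{-1}(x)$ into different components. So we may assume that $W_\alpha=W_z$. We may also assume that all points of $M$ have rank at most $r$, so that $F=F^s$.

Fix a generic cocharacter $\lambda$ of $A$, and put $P=P_\lambda$ and
\[ \tilde X=G\times_PF_\lambda\subset G/P\times X. \]
The projective map $f_\lambda:\tilde X\to X$ has image in $q^{-1}(\Sigma_\alpha)$.

\begin{lemma}\label{fixed}
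The $A$-fixed points of $\tilde X$ lying over $F$ form the disjoint union of the sets $\{wP\}\times F$ for $w\in W_\alpha$.
\end{lemma}
\begin{proof}
These sets consist of fixed points. They are disjoint because $N_G(A)\cap P=L$.

Conversely, let $(gP,y)\in\tilde X$ be fixed, with $y\in F$. Then $A$ lies in a maximal torus of $gPg^{-1}$. After changing $g$ within its coset, $\lambda'=g\lambda g^{-1}$ lies in this torus, and hence in $L$. The limit of $y$ under $\lambda'$ exists and belongs to $gF$. By Proposition \ref{strata}(2), the orbit map $L/A\to X$ of $y$ is finite. So $\lambda'$ lies in $A$, and $y$ is its own limit. Thus $y\in gF$.

It follows that $A$ and $gAg^{-1}$ both fix $y$. They commute, because $A\subset Z_G(\lambda')=Z_G(gAg^{-1})$. As $A$ is a maximal torus of $G_y$, they are equal. Now $F$ and $gF$ are components of $X^A$ containing $y$, so $g$ represents an element of $W_\alpha$.
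\end{proof}

Let $h\in H_A$. Lift it to $\Ho^*(BL)=\Ho^*(BP)$ and pull it back to a class $\tilde h\in\Ho^*_G(\tilde X)$. Its Gysin image $f_{\lambda*}\tilde h\in\Ho^*_G(X)$ vanishes outside $q^{-1}(\Sigma_\alpha)$. Hence the restriction of this class to $\Ho^*_A(\{z\})=H_A$ lies in $\cJ^*_{\alpha,x}$.

We compute this restriction by the localization formula for $A$. Each component in Lemma \ref{fixed} maps isomorphically to $F$. The normal space of $\{P\}\times F$ in $\tilde X$ is $\fg^{\lambda<0}\oplus(T_zX)^{\lambda>0}$. The normal space of $F$ in $X$ is $(T_zX)^{\lambda<0}\oplus(T_zX)^{\lambda>0}$. So this component contributes $he_\lambda$, and the others contribute its translates:
\[ (f_{\lambda*}\tilde h)|_z=\sum_{w\in W_z}w(he_\lambda). \]
Since $e_\lambda H_A=J_\alpha$, these sums exhaust $J_\alpha^{W_z}$.

\subsection{The upper bound}

We know that $\cJ^*_{\alpha,x}\subset H_A^{W_z}$. The primitive characters of $A$, taken up to sign, are pairwise coprime in $H_A$. So it suffices to show
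\begin{equation}\label{div}
\cJ^*_{\alpha,x}\subset\chi^{m}H_A\qquad\text{whenever }m=m(\chi)>0.
\end{equation}

Let $A'\subset A$ be the torus $\ker\chi$, and put $G'=Z_G(A')$. Let $X'$ be the component of $X^{A'}$ containing $F$, with good quotient $q':X'\to M'$. Then $(A,F)$ is a stable face of the smooth $G'$-variety $X'$. Let $\Sigma'\subset M'$ be its stratum, $x'=q'(z)$, and $\cJ'\subset H_A$ the stalk at $x'$ of its multiplicity sheaf.

By Lemma \ref{closed}, the map $M'\to M$ preserves ranks. By Proposition \ref{strata}(1), the preimage of $\Sigma_\alpha$ therefore coincides with $\Sigma'$ near $x'$. So a class vanishing away from $\Sigma_\alpha$ restricts on $X'/G'$ to a class vanishing away from $\Sigma'$. That is,
\[ \cJ^*_{\alpha,x}\subset\cJ'. \]

\begin{lemma}\label{codim}
The set $q'^{-1}(\Sigma')$ has codimension at least $m$ in $X'$.
\end{lemma}
\begin{proof}
Fix a cocharacter $\mu$ of $A$ with $\langle\chi,\mu\rangle>0$. As $A'$ is central in $G'$ and acts trivially on $X'$, both $\mu$ and $-\mu$ are generic for $X'$. Let $F'_{\pm\mu}\subset X'$ be their attractors to $F$, and $P'_{\pm\mu}\subset G'$ their parabolics.

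Let $y$ lie over $\Sigma'$. By (K), after translating $y$ there is a one-parameter subgroup $\lambda$ of $G'$ moving $y$ to a limit $z'\in F^s$. Then $\lambda$ fixes $z'$, and $A$ is a maximal torus of $G'_{z'}$. After a further translation by $G'_{z'}$, we may assume that $\lambda$ lies in $A$. Since $A$ acts through $\chi$, we get $y\in F'_\mu$ or $y\in F'_{-\mu}$.

So $q'^{-1}(\Sigma')$ is covered by the images of $G'\times_{P'_{\pm\mu}}F'_{\pm\mu}$. These have dimension
\[ \dim X'-\dim(T_zX')^{\pm\mu<0}+\dim(\fg^{A'})^{\pm\mu<0}=\dim X'-m(\mp\chi). \]
By symmetry, both numbers equal $\dim X'-m$.
\end{proof}

Put $\bar G=G'/A'$, which acts on $X'$ with the same good quotient. Let $\bar\cJ\subset H_{A/A'}=\Ql[\chi]$ be the analogue of $\cJ'$ for $X'/\bar G$. This stack is smooth. By Lemma \ref{codim} and semi-purity, its local cohomology along the preimage of $\Sigma'$ vanishes in degrees less than $2m$. Hence $\bar\cJ\subset\chi^m\Ql[\chi]$.

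Finally, choose characters of $G'$ restricting to a basis of $X^*(A')\otimes\mathbb Q$, with first Chern classes $v_1,\dots,v_{r-1}$. The map $X'/G'\to X'/\bar G$ is a gerbe with fiber $BA'$. By Leray--Hirsch, the direct image of $\Ql$ along it is the constant complex $\Ql[v_1,\dots,v_{r-1}]$. Therefore
\[ \cJ'=\bar\cJ\cdot\Ql[v_1,\dots,v_{r-1}]\subset\chi^mH_A. \]
This proves \eqref{div} and completes the proof of Theorem \ref{multiplicity}. \qed

\end{document}
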